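\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbf C}
\newcommand{\RR}{\mathbf R}
\newcommand{\HH}{\mathbf H}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\SLE}{\operatorname{SLE}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\ep}{\epsilon}

\title{Almost sure Sobolev removability of simple SLE}
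\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\eta$ be a chordal Schramm-Loewner evolution ($\SLE_\kappa$) with $\kappa\in(0,4]$. A closed subset of the plane is $W^{1,p}$-removable if every continuous function which is of class $W^{1,p}$ off the set is of class $W^{1,p}$ across it. We prove that $\eta$ is a.s.\ $W^{1,p}$-removable for every $p\in[1,\infty]$. This settles the Sobolev removability problem for all simple SLE curves, including $\SLE_4$, to which the Jones-Smirnov criterion does not apply. As corollaries, we obtain a short new proof that $\SLE_4$ is conformally removable, we extend this to unions of curves with an arbitrary joint law, and we show that any two points off $\eta$ can be joined by a path of nearly minimal length which meets $\eta$ only finitely many times.
\end{abstract}

\tableofcontents

\section{Introduction}

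The Schramm-Loewner evolution $\SLE_\kappa$ \cite{schramm} is the random curve obtained by driving the Loewner equation with a Brownian motion of speed $\kappa$. It is simple exactly when $\kappa\leq 4$ \cite{rs}. In this range it is also the interface produced by conformally welding two Liouville quantum gravity surfaces (see \cite{zipper} for $\kappa<4$), so one would like to know which analytic objects defined on its two sides can be glued across it.

Questions of this kind are questions about removability. A closed set is \emph{conformally removable} if every homeomorphism of the plane which is conformal off the set is conformal everywhere. It is \emph{Sobolev removable} if the corresponding statement holds for continuous functions in a Sobolev space $W^{1,p}$. Removability for $W^{1,2}$ implies conformal removability, and we know of no general converse. For sets of zero area the property becomes stronger as $p$ decreases, so the strongest case is $p=1$.

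The classical sufficient conditions are stated in terms of one complementary domain. Jones \cite{jones} treated boundaries of John domains. Jones and Smirnov \cite{js} gave a summability condition on shadows of Whitney squares, which shows that boundaries of H\"older domains are $W^{1,2}$-removable; see also \cite{kn}. Their condition has a version for other exponents, but it becomes more restrictive as $p$ decreases, and for $p=1$ it is a John-type condition which excludes arbitrarily narrow fjords. Ntalampekos \cite{nt-detour,nt-cned} has developed criteria based on paths which cross the set rarely. Natural random curves need not be removable: the graph of Brownian motion is not $W^{1,p}$-removable for any finite $p$, by Doherty and Miller \cite{dm}, and is not conformally removable, by recent work of Liu \cite{liu}.

For $\kappa<4$, Rohde and Schramm \cite{rs} showed that $\SLE_\kappa$ bounds H\"older domains, so it is $W^{1,2}$-removable by \cite{js}. The critical value $\kappa=4$ is different. Kavvadias, Miller, and Schoug proved that the Jones-Smirnov condition fails for $\SLE_4$ \cite{kms-reg}, and then proved by another method that $\SLE_4$ is conformally removable \cite{kms-4}. They extended the latter result to a range of non-simple curves in \cite{kms-nonsimple}. These removability theorems concern homeomorphisms. To our knowledge it has remained open whether $\SLE_4$ is $W^{1,2}$-removable, and whether $\SLE_\kappa$ is $W^{1,1}$-removable for even one $\kappa>0$.

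We will answer both questions. The main tool is the method which Gwynne, Miller, and Sun \cite{gms} used to compute the multifractal spectrum of SLE. They estimate derivatives by re-weighting the reverse Loewner flow with a martingale. They then construct a large set of ``perfect points'' at which, on every scale, both the incoming and the outgoing strand are under control and the finer part of the curve is enclosed in a pocket. We will use such points as places at which to cross the curve. Because they can be made to form a set of dimension greater than one, they support a function which is monotone along $\eta$ and Lipschitz in the plane, and the level sets of this function cross $\eta$ only once. The pockets in \cite{gms} are bounded by flow lines of a Gaussian free field. Ours are images of half-disks under Loewner maps, and we index the construction by time, as in \cite{lawler-reverse,jl-tip}. The plan of surrounding each point by many annuli in which the curve can be crossed comes from \cite{kms-4}; compare also \cite{ajks}.

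\subsection{Removability definition}

\begin{defn}
Let $p\in[1,\infty]$. A closed set $K\subset\CC$ is \emph{$W^{1,p}$-removable} if, for every open set $\Omega\subset\CC$, every continuous function $v:\Omega\to\RR$ which belongs to $W^{1,p}(\Omega\setminus K)$ belongs to $W^{1,p}(\Omega)$.
\end{defn}

\subsection{Main results}

Throughout the paper $\kappa\in(0,4]$ is fixed and $\eta$ is a chordal $\SLE_\kappa$ from $0$ to $\infty$ in the upper half-plane $\HH$. We write $\eta$ for its range as well.

\begin{thm}\label{main}
Almost surely, $\eta$ is $W^{1,p}$-removable for every $p\in[1,\infty]$.
\end{thm}

We will deduce Theorem~\ref{main} from a geometric statement. It says that the intersections of a line with $\eta$ can be reduced to a finite number at arbitrarily small cost, whichever integrable weight is used to measure the cost.

\begin{thm}\label{detour}
Almost surely, the following holds for every locally integrable Borel function $w:\CC\to[0,\infty]$, every direction, and almost every line $\ell$ in that direction. For all distinct $x,y\in\ell\setminus\eta$ and all $\ep>0$, there is a rectifiable arc $\sigma$ from $x$ to $y$ which stays within distance $\ep$ of $[x,y]$, meets $\eta$ in finitely many points, and satisfies
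\[
\int_\sigma w\,ds\leq\int_{[x,y]}w\,ds+\ep .
\]
\end{thm}

\begin{remark}
We do not treat $\kappa\in(4,8)$. The proof uses that $\eta$ is simple, and that the exponents in Lemmas~\ref{pocket} and~\ref{return} can be taken arbitrarily close to $2$.
\end{remark}

\subsection{Conformal removability of unions}

Sobolev removability is a local property, so it passes to unions.

\begin{cor}\label{unions}
Let $\eta_1,\eta_2,\ldots$ be random curves with any joint law, where $\eta_i$ is the image of a chordal $\SLE_{\kappa_i}$ in $\HH$, $\kappa_i\in(0,4]$, under a possibly random similarity of $\CC$. Almost surely, every closed set $K\subset\bigcup_i\eta_i$ is $W^{1,p}$-removable for all $p\in[1,\infty]$ and is conformally removable.
\end{cor}
\begin{proof}
Let $v$ be continuous on $\Omega$ and in $W^{1,p}(\Omega\setminus K)$. Let $S\subset K$ be the relatively closed set of points of $\Omega$ which have no neighborhood on which $v$ is of class $W^{1,p}$. Since $K$ has zero area, it suffices to show that $S$ is empty. If it is not, the Baire category theorem gives a disk $U$ with closure in $\Omega$ and an index $i$ with $\emptyset\neq S\cap U\subset\eta_i$. Then $v\in W^{1,p}(U\setminus\eta_i)$, so $v\in W^{1,p}(U)$ by Theorem~\ref{main}, a contradiction.

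If $F$ is a homeomorphism of $\CC$ which is conformal off $K$, then $\int_{U\setminus K}|F'|^2\leq\operatorname{Area}F(U)$ for each disk $U$. Hence $F\in W^{1,2}(U)$, and $F$ is holomorphic by Weyl's lemma.
\end{proof}

For a single $\SLE_4$, the last assertion of the corollary is the theorem of \cite{kms-4}. We use no results from that paper.

\subsection{Nearly straight paths}

Next take $w\equiv1$ in Theorem~\ref{detour}, and use a line which passes very close to two given points. This gives the following property, a form of permeability in the sense of \cite{ls}.

\begin{cor}
Almost surely, for all $x,y\in\CC\setminus\eta$ and $\ep>0$ there is a path from $x$ to $y$ of length at most $|x-y|+\ep$ which meets $\eta$ in finitely many points.
\end{cor}

\subsection{Outline}

Section~\ref{sec-prelim} fixes notation and introduces \emph{gates}, the monotone Lipschitz functions mentioned above. Section~\ref{sec-1pt} contains three one-point estimates. They concern the event that a half-disk is mapped to a pocket away from the real line, the derivative of the Loewner map near the tip, and late returns of the curve to its starting point.

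In Section~\ref{sec-2pt} we use the first two estimates to construct perfect times. A two-point estimate then shows that every segment of $\eta$ has a gate.

In Section~\ref{sec-cutoff} we combine a gate before a given time with a gate after it. This produces a cutoff function whose level sets surround a short segment of $\eta$ and cross $\eta$ only twice. We show that, apart from a set of times whose image has zero length, every time has such a function on a positive proportion of scales.

In Section~\ref{sec-proofs} we replace the parts of a line near $\eta$ by detours along these level sets. The positive proportion of scales supplies many different coverings of the curve. Averaging over them is what allows us to reach $p=1$.

\section{Preliminaries}\label{sec-prelim}

This section collects our notation and the standard facts about the Loewner equation which we will need.

\subsection{Basic notation}

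For $r>0$ and $M\geq2$, let
\[
D_r:=\{z:|z|\leq r,\ \im z\geq0\},\qquad Q_M:=\{z:|\re z|\leq M,\ M^{-1}\leq\im z\leq M\}.
\]
The letters $C$ and $c$ denote positive constants which depend only on $\kappa$ and may change from line to line. We write $a\preceq b$ if $a$ is at most a constant times $b$, where the constant may also depend on auxiliary parameters (such as $\ep,A,N,M$) but not on the scale or the location. The Lebesgue measure of $F\subset\RR$ is $|F|$.

\subsection{Schramm-Loewner evolution}

We parameterize $\eta$ by half-plane capacity, with Loewner maps $(g_t)$ and driving function $W=\sqrt\kappa B$. We extend $B$ to a two-sided Brownian motion. Almost surely, $\eta$ is simple, lies in $\HH$ at positive times, tends to $\infty$, and has zero area \cite{rs}. There is a deterministic $\alpha=\alpha(\kappa)>0$ such that $\eta$ is a.s.\ $\alpha$-H\"older continuous on bounded time intervals \cite{jl-holder}.

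Let $\eta_a(t)$, $t\geq a$, be the curve driven by $(W_t-W_a)_{t\geq a}$. For $b\geq a$ let $f_{a,b}:\HH\to\HH\setminus\eta_a([a,b])$ be its inverse centered Loewner map. This map extends continuously to $\RR$ and takes $0$ to $\eta_a(b)$. These objects are defined for all $a\geq0$ simultaneously, since $\eta_a=f_{0,a}^{-1}\circ\eta$. Both $f_{a,b}$ and $\eta_a|_{[a,b]}$ are determined by the increments of $W$ on $[a,b]$, and
\[
f_{a,t}=f_{a,b}\circ f_{b,t},\qquad \eta_a(t)=f_{a,b}(\eta_b(t)),\qquad a\leq b\leq t.
\]
Put
\[
\omega(a,b):=\sqrt{b-a}+\sup_{s,t\in[a,b]}|W_s-W_t| ,
\]
which is subadditive under concatenation of intervals. By \cite[Corollary~3.44 and Lemma~4.13]{lawler-book},
\begin{equation}\label{move}
|f_{a,b}(z)-z|\leq13\,\omega(a,b),\qquad |\eta_a(t)|\leq13\,\omega(a,b)\quad\text{for }t\in[a,b].
\end{equation}
The reverse Loewner equation gives, for $z\in\HH$,
\begin{equation}\label{height}
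\im z\leq\im f_{a,b}(z)\leq\sqrt{(\im z)^2+4(b-a)},\qquad
\frac{\im z}{\im f_{a,b}(z)}\leq|f_{a,b}'(z)|\leq\frac{\im f_{a,b}(z)}{\im z}.
\end{equation}
Finally, if $f$ is conformal on $\HH$ and $z\in rQ_M$, the Koebe theorems give
\begin{equation}\label{koebe}
M^{-C}\leq\frac{|f'(z)|}{|f'(ir)|}\leq M^{C},\qquad \dist(f(z),\partial f(\HH))\geq M^{-C}r|f'(ir)|.
\end{equation}

\subsection{Gates}\label{sec-gates}

\begin{defn}
Let $\beta:[a,b]\to\CC$ be a simple curve. A \emph{gate} for $\beta$ on $[a,b]$ is a non-decreasing function $\phi:[a,b]\to[0,1]$, equal to $0$ near $a$ and to $1$ near $b$, such that $\phi\circ\beta^{-1}$ is Lipschitz for the Euclidean distance on $\beta([a,b])$.
\end{defn}

Any non-constant non-decreasing function with this Lipschitz property yields a gate after truncation and an affine change. If $\beta$ is part of a simple curve on a larger compact interval, then a gate for $\beta$, extended by constants, is a gate for the larger curve. Indeed, the new pairs of times at which $\phi$ takes different values are uniformly separated, and hence so are their images. Gates are also preserved by bi-Lipschitz maps.

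\section{One point estimates}\label{sec-1pt}

In this section we will prove the three estimates on which the rest of the paper rests.

\subsection{Pockets}

We think of $f_{a,b}(D_r)$ as a pocket: it contains the part of $\eta_a$ drawn shortly after time $b$. We will need the pocket to be disjoint from the real line.

\begin{lem}\label{pocket}
For $r,T>0$, we have $\PP(f_{0,T}(D_r)\not\subset\HH)\leq Cr^2/T$.
\end{lem}
\begin{proof}
Let $X^\pm_t=g_t(0^\pm)-W_t$. The map $f_{0,T}$ takes $(X_T^-,X_T^+)$ into $\eta((0,T])\subset\HH$, so on the event in question one of $|X_T^\pm|$ is at most $r$. Each of $|X^\pm|/\sqrt\kappa$ is a Bessel process of dimension $1+4/\kappa\geq2$ started from $0$. The probability is therefore at most $\min\{1,C(r/\sqrt T)^{1+4/\kappa}\}$.
\end{proof}

\subsection{Derivative estimate via re-weighting}

\begin{lem}\label{deriv}
There is a $\zeta=\zeta(\kappa)>0$ such that for all sufficiently large $A$, all $y\in(0,1/A)$, and all $T\in[1/2,1]$,
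\[
\EE\left(|f_{0,T}'(iy)|\,;\ \im f_{0,T}(iy)\geq1/A\right)\geq A^{-C}y^{1-\zeta}.
\]
\end{lem}
\begin{proof}
Let $(h_t)$ be the centered reverse $\SLE_\kappa$ flow, so that $h_T$ has the law of $f_{0,T}$. Write $h_t(iy)=Z_t=X_t+iY_t$. For $\rho\in\RR$, the process
\[
\mathcal M_t=|h_t'(iy)|^{(8+2\kappa-\rho)\rho/(8\kappa)}\,Y_t^{-\rho^2/(8\kappa)}\,|Z_t|^{\rho/\kappa}
\]
is a martingale, and under the law $\PP_*$ weighted by $\mathcal M$,
\[
dX_t=(\rho-2)\frac{X_t}{|Z_t|^2}\,dt-\sqrt\kappa\,dB^*_t,\qquad dY_t=\frac{2Y_t}{|Z_t|^2}\,dt
\]
for a Brownian motion $B^*$; see \cite{lawler-reverse} and \cite[Section~3.1]{gms}. We take $\rho=4+\kappa-\sqrt{16+\kappa^2}\in(0,4)$. Then the exponent of $|h_t'(iy)|$ is $1$, and $\mathcal M_0=y^{1-\zeta}$ with $\zeta=\rho/4$.

Change time by $ds=|Z_t|^{-2}dt$, so that $Y=ye^{2s}$. Under $\PP_*$, the ratio $U=X/Y$ is a diffusion with drift $(\rho-4)U$ and variance rate $\kappa(1+U^2)$. Hence $V=\sqrt{1+U^2}=|Z|/Y$ has drift
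\[
(\rho-4)\frac{U^2}{V}+\frac{\kappa}{2V}\leq C-cV .
\]
Since $V_0=1$, we get $\sup_s\EE_*V_s\leq C$. Moreover $e^{-Cs}V_s$ is a supermartingale, so the probability that $V$ exceeds $x$ during a given unit interval is at most $C/x$.

Let $\tau$ be the time at which $Y=1/A$, and let $s_*$ be the corresponding deterministic value of $s$. With $\PP_*$-probability at least $1-CA^{-1/2}\geq1/2$, we have $V_s\leq A^{1/2}e^j$ for all integers $j\geq0$ and all $s\geq 0$ in $[s_*-j-1,s_*-j]$. On this event $|Z|\leq A^{-1/2}e^{-j}$ on the $j$th interval. Thus $\tau=\int_0^{s_*}|Z|^2\,ds\leq1/2$ and $|Z_\tau|\leq1$, and so $\mathcal M_\tau\leq A^C|h_\tau'(iy)|$. It follows that
\[
\EE\left(|h_\tau'(iy)|\,;\ \tau\leq1/2\right)\geq\tfrac12A^{-C}y^{1-\zeta}.
\]
On $\{\tau\leq1/2\}$, \eqref{height} gives $Y_T\geq1/A$ and $|h_T'(iy)|\geq|h_\tau'(iy)|/(3A)$.
\end{proof}

\subsection{Late returns}

\begin{lem}\label{return}
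For each $\ep\in(0,1)$ and all $R\geq1$,
\[
\PP\left(\eta([R^2,\infty))\cap D_1\neq\emptyset\right)\preceq R^{-2+\ep}.
\]
\end{lem}
\begin{proof}
We will gain one power of $R$ from harmonic measure and another from a boundary hitting estimate. The comparison with excursion measure below is in the spirit of \cite{fl}. We may assume that $R$ is large.

\emph{Step 1.} Let $H(t)$ be the limit as $y\to\infty$ of $\pi y$ times the probability that a Brownian motion from $iy$ hits $D_2$ no later than $\RR\cup\eta([0,t])$. Then $H$ is non-increasing. We claim that
\begin{equation}\label{hm}
\EE H(n)\leq Cn^{-1/2},\qquad n=1,2,\ldots
\end{equation}
A Brownian motion started in $D_2$ hits $\RR$ inside $D_4$ before reaching radius $4$ with probability at least $c$. Hence $H(j)\leq C|\{x\in\RR:f_{0,j}(x)\in D_4\}|$.

The map $f_{0,j}$ has the law of $f_{-j,0}$. For fixed $x$, the sequence $Z_j=f_{-j,0}(x)$ is a Markov chain with non-decreasing imaginary part. Since $f_{0,1}$ is continuous and $f_{0,1}(0)\in\HH$, scaling gives an integer $m=m(\kappa)$ such that $\im f_{0,m}>4$ on $D_4$ with probability at least $1/2$. So after each visit to $D_4$, the chain has conditional probability at least $1/2$ to leave $D_4$ for good within $m$ steps. By \eqref{move}, it can visit $D_4$ by time $n$ only if $|x|\leq4+13\,\omega(-n,0)$. Therefore
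\[
n\,\EE H(n)\leq C\int_\RR\sum_{j=1}^n\PP(f_{-j,0}(x)\in D_4)\,dx\leq C\,\EE\big(4+13\,\omega(-n,0)\big)\leq C\sqrt n .
\]

\emph{Step 2.} Let $\tau\leq R^2$ be the first time that $|\eta|=R$, and put
\[
F:=\{x\in\RR:f_{0,\tau}(x)\in D_2\},\qquad J:=\int_F\frac{dx}{|x|}.
\]
Let $T=\lfloor R^{2-2\ep}\rfloor$. We claim that $J\leq CH(T)/R$ on the event $\{\eta([0,T])\subset D_{R/3}\}$.

Up to a constant factor, $J$ is the mass of the Brownian excursions in $\HH$ which start in $F$ and end on the opposite side of $0$. The image of such an excursion under $f_{0,\tau}$ starts in $D_2$ and crosses the radial ray from $\eta(\tau)$ to $\infty$, so it reaches radius $R$. Stop it there and reverse time. This bounds $J$ by a constant times the mass of the excursions in the half-disk of radius $R$ which start on the semicircle and hit $D_2$ no later than $\RR\cup\eta([0,T])$. The hitting measure of the semicircle of radius $R/2$ by excursions from the outer semicircle has density at most $CR^{-1}\sin(\arg z)$ with respect to arc length. For Brownian motion from $\infty$, normalized as in Step~1, this density is a constant times $\sin(\arg z)$. The claim follows from the strong Markov property.

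\emph{Step 3.} We next show that
\begin{equation}\label{hit}
\PP\left(\eta([\tau,\infty))\cap D_1\neq\emptyset\,\big|\,\eta|_{[0,\tau]}\right)\leq CJ .
\end{equation}
We may assume that $J$ is less than a small constant. We must bound the probability that an independent $\SLE_\kappa$ hits $K:=\{z\in\HH:f_{0,\tau}(z)\in D_1\}$. As in Step~1, $F$ has harmonic measure at least some $c_1>0$ from each $z\in K$.

The Poisson kernel of $\HH$ at $(z,x)$ is at most $C/|x|$ if $\im z>|\re z|/10$ or if $|x|\notin[|z|/2,2|z|]$. Let $K_j=\{z\in K:2^j\leq|z|<2^{j+1}\}$ and $F_j=\{x\in F:2^{j-1}\leq|x|\leq2^{j+2}\}$. Since $J$ is small, each $z\in K_j$ satisfies $\im z\leq|\re z|/10$ and gives harmonic measure at least $c_1/2$ to $F_j$. By the weak type $(1,1)$ inequality for the non-tangential maximal function, the open set
\[
\bigcup_{z\in K_j}(\re z-2\im z,\ \re z+2\im z)
\]
has measure at most $C|F_j|$. To each of its components associate the disk with the same center and with radius equal to its length. These disks cover $K_j$, and their centers have modulus at least $c2^j$.

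By \cite{ak}, the probability that $\SLE_\kappa$ hits the disk with center $x\in\RR$ and radius $r\leq|x|/3$ is at most $C(r/|x|)^{8/\kappa-1}\leq Cr/|x|$. So the probability of hitting $K$ is at most $C\sum_j2^{-j}|F_j|\leq CJ$.

By \eqref{move}, the probability that $\eta([0,T])\not\subset D_{R/3}$ decays faster than any power of $R$. The lemma now follows from \eqref{hm}, Step~2, and \eqref{hit}.
\end{proof}

\section{Two point estimate and existence of gates}\label{sec-2pt}

This section is devoted to the following proposition.

\begin{prop}\label{gates}
Fix $a\in\RR$. Almost surely, $\eta_a$ has a gate on $[a,b]$ for every $b>a$.
\end{prop}

We will find an exponent $\gamma$ and a set of times of dimension greater than $\gamma$ such that $|\eta(s)-\eta(t)|\succeq(t-s)^\gamma$ whenever $[s,t]$ contains one of these times. The distribution function of a Frostman measure on this set will give a gate.

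\subsection{Events for the perfect times}

Let $N$ be a large integer and let $A$ be an integer which is large depending on $N$. Set
\begin{equation}\label{scales}
L:=A^N,\qquad r_k:=L^{-k},\qquad t_k:=r_k^2 .
\end{equation}
We also use parameters $\delta,M,\lambda>0$, which are chosen just below. Let $u\in[1,2]$ and $k\geq0$.

With $[a,b]=[u-t_k,u-t_{k+1}]$, let $E_k^-(u)$ be the event that the following hold.
\begin{enumerate}[(P1)]
\item $\omega(a,b)\leq Ar_k/10$.
\item $\im f_{a,b}\geq r_k/M$ on $D_{A^2r_{k+1}}$.
\item $\im f_{a,b}(ir_{k+1})\geq r_k/A$ and $|f_{a,b}'(ir_{k+1})|\geq\lambda$.
\end{enumerate}
With $[a,b]=[u+t_{k+1},u+t_k]$, let $E_k^+(u)$ be the event that the following hold.
\begin{enumerate}[(F1)]
\item $\omega(a,b)\leq Ar_k/10$.
\item $\im f_{a,b}\geq r_k/M$ on $D_{\delta r_k}$.
\item For each $t\in[a,b]$, either $|\eta_a(t)|\leq\delta r_{k+1}$ or $\im\eta_a(t)\geq r_k/M$.
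\end{enumerate}
For fixed $u$ all of these events are independent. By scaling, $p:=\PP(E_k^-(u)\cap E_k^+(u))$ does not depend on $k$ or $u$. Define
\[
E_n(u):=\{\omega(u-t_n,u+t_n)\leq Ar_n/2\}\cap\bigcap_{k=0}^{n-1}\left(E_k^-(u)\cap E_k^+(u)\right).
\]

\begin{lem}\label{block}
If $N$ is large and $A$ is large depending on $N$, we can choose $\delta$, $M$, and $\lambda\leq3L$ so that
\[
\lambda p\geq A^{-C}L^{\zeta-1},
\]
where $\zeta$ is as in Lemma~\ref{deriv}. Moreover, $p^n/2\leq\PP(E_n(u))\leq p^n$.
\end{lem}
\begin{proof}
The curve lies in $\HH$ at positive times. So $\PP(E_0^+(u))\geq1/2$ if $A$ is large, $\delta$ is then taken small, and $M$ is then taken large. By Lemma~\ref{pocket} and the Gaussian tail bound, after increasing $M$ the probability that (P1) or (P2) fails is at most $CA^4L^{-2}$.

By \eqref{height}, the derivative in (P3) has modulus between $1/(3L)$ and $3L$. Apply Lemma~\ref{deriv} with $y=1/L$ and $T=1-L^{-2}$. The failure of (P1) or (P2) contributes at most $CA^4L^{-1}$ to the expectation there, which is less than half of the lower bound if $N$ is large. Splitting the range of the derivative into $O(\log L)\leq A$ dyadic intervals gives the required $\lambda$. The last statement follows from independence.
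\end{proof}

\subsection{Analytic properties}

On $E_n(u)$, subadditivity of $\omega$ gives
\begin{equation}\label{osc}
\omega(u-t_k,u+t_k)\leq Ar_k,\qquad 0\leq k\leq n.
\end{equation}
The Euclidean size of the $k$th stage is measured by $S_k:=r_k|f_{0,u-t_k}'(ir_k)|$. By \eqref{height}, $S_0\geq1/3$. By (P1), (P3), and \eqref{move}, the point $f_{u-t_k,u-t_{k+1}}(ir_{k+1})$ lies in $r_kQ_{2A}$. The chain rule and \eqref{koebe} therefore show that $S_{k+1}\geq\theta S_k$ for $k<n$, where
\[
\theta:=\lambda L^{-1}A^{-C_0}<1
\]
for an absolute constant $C_0\geq1$. By Lemma~\ref{block}, $L^2p\theta\geq A^{-C}L^\zeta$. We now fix $N$ large enough that this exceeds $1$, and then fix the other parameters. Define $\gamma$ and $d$ by
\begin{equation}\label{exponents}
\theta=L^{-2\gamma},\qquad p=L^{-2(1-d)},\qquad\text{so that}\qquad 0<\gamma<d\leq1 .
\end{equation}
Thus $S_k\geq t_k^\gamma/3$ for $k\leq n$ on $E_n(u)$.

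\begin{lem}\label{chord}
There is a deterministic $c_*>0$, independent of $n$ and $u$, such that on $E_n(u)$,
\[
|\eta(s)-\eta(t)|\geq c_*(t-s)^\gamma\qquad\text{whenever } s\leq u\leq t\text{ and }t_{n-5}\leq t-s\leq1 .
\]
\end{lem}
\begin{proof}
Choose $k$ with $t_{k+1}<t-s\leq t_k$.

Suppose first that $t-u\leq t_{k+3}$. Then $s<a:=u-t_{k+2}$. By \eqref{move} and \eqref{osc}, $\eta_{u-t_{k+3}}(t)$ lies in $D_{A^2r_{k+3}}$. So (P2) gives $\im\eta_a(t)\geq r_{k+2}/M$, while $|\eta_a(t)|\leq13Ar_{k+2}$. By \eqref{koebe} applied to $f_{0,a}$,
\[
|\eta(s)-\eta(t)|\geq\dist(\eta(t),\eta([0,a]))\succeq S_{k+2}\succeq t_k^\gamma .
\]

Otherwise $t-u\in[t_{j+1},t_j]$ for some $j\in\{k,k+1,k+2\}$. Let $z=\eta_u(t)$. Use (F3) at scale $j$ and, in its first alternative, (F2) at scale $j+1$. Since the maps $f_{a,b}$ increase imaginary parts, we get $\im z\geq r_{j+1}/M$. Both $z$ and $f_{u-t_j,u}(z)$ have modulus at most $13Ar_j$. By \eqref{height}, \eqref{koebe}, and the chain rule, $r_j|f_{0,u}'(z)|\succeq S_j$. The Koebe quarter theorem now gives $\dist(\eta(t),\eta([0,u]))\succeq S_j\succeq t_k^\gamma$.
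\end{proof}

\subsection{Probabilistic properties}

\begin{lem}\label{2pt}
For distinct $u,v\in[1,2]$ and $n\geq1$, we have $\PP(E_n(u)\cap E_n(v))\preceq p^{2n}|u-v|^{d-1}$.
\end{lem}
\begin{proof}
Choose $m$ with $t_{m+1}<|u-v|\leq t_m$, so that $p^{-m}\leq|u-v|^{d-1}$. If $m\geq n-2$, the bound $\PP(E_n(u))\leq p^n$ suffices. Otherwise, consider the events $E_k^\pm(u)$ for $k\leq m-2$, together with $E_k^\pm(u)$ and $E_k^\pm(v)$ for $m+2\leq k<n$. They depend on the increments of $W$ over intervals with disjoint interiors, so their intersection has probability at most $p^{2n-m-5}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{gates}]
Let $\mathcal P$ be the closed set of times $u\in[1,2]$ such that $|\eta(s)-\eta(t)|\geq c_*(t-s)^\gamma$ whenever $s\leq u\leq t$ and $t-s\leq1$. Let $\nu_n(du)=p^{-n}\mathbf 1_{E_n(u)}\,du$ on $[1,2]$, and fix $\gamma'\in(\gamma,d)$. The expected mass of $\nu_n$ is at least $1/2$, and by Lemma~\ref{2pt},
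\[
\sup_n\EE\iint\frac{\nu_n(du)\,\nu_n(dv)}{|u-v|^{\gamma'}}<\infty .
\]
This also bounds the second moment of the mass. By the Paley-Zygmund and Markov inequalities, with positive probability there is a subsequence along which the masses are bounded below and the energies are bounded above. A weak limit point of this subsequence is a non-zero measure of finite $\gamma'$-energy. It is supported on $\mathcal P$, by Lemma~\ref{chord} and the continuity of $\eta$.

Thus, with positive probability, $\mathcal P$ has Hausdorff dimension greater than $\gamma$. Frostman's lemma then gives a non-zero measure $\nu$ on $\mathcal P$ with $\nu([s,t])\leq(t-s)^\gamma$ for all $s<t$ (see \cite[Chapter~4]{mp}). If $\nu([s,t])>0$ then $[s,t]$ meets $\mathcal P$. Hence
\[
\nu([s,t])\leq c_*^{-1}|\eta(s)-\eta(t)|,\qquad1\leq s<t\leq2 .
\]
By Section~\ref{sec-gates}, $\eta$ has a gate on $[0,2]$ with some probability $p_0>0$.

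Now fix $b>a$ and divide $[a,b]$ into $m$ equal intervals $[a_i,a_{i+1}]$. The events that $\eta_{a_i}$ has a gate on $[a_i,a_{i+1}]$ are independent, and each has probability $p_0$ by scaling. Such a gate is constant near $a_i$, and $f_{a,a_i}$ is bi-Lipschitz on compact subsets of $\HH$. So it gives a gate for $\eta_a$ on $[a,b]$. We conclude by letting $m\to\infty$ and then taking a sequence of values of $b$ decreasing to $a$.
\end{proof}

\section{Cutoff functions}\label{sec-cutoff}

In this section we will cover almost all of $\eta$ by segments which are surrounded by many loops crossing $\eta$ only twice. We keep the notation \eqref{scales} but choose the parameters afresh, in the following order: a small $\ep>0$, an integer $N\geq1/\ep$, a large integer $A$, and a large $M\geq15A$.

\subsection{Good scales}

\begin{defn}\label{good}
Let $u\geq1$ and $k\geq1$, and put $a=u-t_k$. We say that $k$ is a \emph{good scale} for $u$ if $\omega(u-t_k,u+t_k)\leq Ar_k$ and there is a function $\psi:\CC\to[0,1]$ with the following properties.
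\begin{enumerate}
\item $\psi$ is $(3M^2/r_k)$-Lipschitz and is supported in $r_kQ_M$.
\item $\psi\circ\eta_a$ is non-decreasing on $[a,u]$, non-increasing on $[u,\infty)$, and equal to $1$ on $[u-t_{k+1},u+t_{k+1}]$.
\end{enumerate}
\end{defn}

We will build $\psi$ from two functions, one depending on the past of $u$ and one on its future. Fix $u$ and $k$, and write
\[
a=u-t_k,\qquad b=u-t_{k+1},\qquad b'=u+t_{k+1},\qquad a'=u+t_{k-1},\qquad P=f_{a,b}(D_{A^2r_{k+1}}).
\]
Let $\tau$ be the first time that $|\eta_{b'}|=r_{k+1}$. Then $b'<\tau\leq b'+t_{k+1}\leq u+t_k$. Consider the following conditions.
\begin{enumerate}[(G1)]
\item $\omega(u-t_j,u+t_j)\leq Ar_j$ for $j=k,k+1$.
\item $P\subset\HH$.
\item $\eta_u([a',\infty))$ is disjoint from $D_{A^2r_k}$.
\item Either (G2) fails, or there is an $(M/r_k)$-Lipschitz function $\psi^-:\CC\to[0,1]$ which is $0$ on $\{\im z\leq r_k/M\}$, is $1$ on $P$, and is non-decreasing along $\eta_a|_{[a,b]}$.
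\item There is an $(M/r_k)$-Lipschitz function $\psi^+:\CC\to[0,1]$ which is $1$ on $\{\im z\leq r_k/M\}$, is $0$ on $\eta_{b'}([\tau,a'])$, and is non-increasing along $\eta_{b'}|_{[b',a']}$.
\end{enumerate}

\begin{lem}\label{build}
If (G1)--(G5) hold, then $k$ is a good scale for $u$.
\end{lem}
\begin{proof}
Let $\widetilde\psi=\psi^+\circ f_{a,b'}^{-1}$ on $f_{a,b'}(\HH)$ and $\widetilde\psi=1$ elsewhere. This function equals $1$ near each boundary point of $f_{a,b'}(\HH)$. By \eqref{height}, $|f_{a,b'}'(z)|\geq1/(3M)$ when $\im z\geq r_k/M$. So $\widetilde\psi$ is $(3M^2/r_k)$-Lipschitz on $\CC$. Let $\chi:\CC\to[0,1]$ be a $(1/r_k)$-Lipschitz function which is $1$ for $|z|\leq14Ar_k$ and $0$ for $|z|\geq15Ar_k$. Set
\[
\psi:=\min\{\psi^-,\widetilde\psi,\chi\}.
\]
The first condition of Definition~\ref{good} is clear. For the second, note that $\chi\circ\eta_a=1$ on $[a,\tau]$ by \eqref{move} and (G1).

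On $\eta_a([a,b])$ we have $\widetilde\psi=1$, so $\psi=\psi^-$ there. For $t\in[b,\tau]$ we have $|\eta_b(t)|\leq(1+13A)r_{k+1}\leq A^2r_{k+1}$, so $\eta_a(t)\in P$. Hence $\psi\circ\eta_a$ equals $1$ on $[b,b']$ and equals $\psi^+\circ\eta_{b'}$ on $[b',\tau]$. On $\eta_a([\tau,a'])$ we have $\widetilde\psi=0$. Finally, for $t\geq a'$, (G3) and \eqref{move} give $|\eta_a(t)|\geq(A^2-13A)r_k\geq15Ar_k$, so $\chi(\eta_a(t))=0$.
\end{proof}

\begin{lem}\label{rare}
For fixed $A$ and $N$, the probability that (G4) or (G5) fails does not depend on $u$ or $k$, and tends to $0$ as $M\to\infty$.
\end{lem}
\begin{proof}
The first assertion follows from scaling. For the second, it suffices to show that a.s.\ both conditions hold for all large $M$.

Suppose that $P\subset\HH$. As $P$ is compact, there is an $s\in(a,b)$ with $\eta_a([a,s])\cap P=\emptyset$. By Proposition~\ref{gates} there is a gate $\phi$ for $\eta_a$ on $[a,s]$, which we extend by $1$ to $[a,b]$. Choose $h>0$ so that $P\cup\eta_a(\{\phi>0\})$ lies above height $2h$. The function which equals $\phi\circ\eta_a^{-1}$ on $\eta_a([a,b])$, $1$ on $P$, and $0$ on $\{\im z\leq h\}$ is well defined and Lipschitz. Any Lipschitz extension to $\CC$ with values in $[0,1]$ serves as $\psi^-$ for large $M$.

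Similarly, let $\phi$ be a gate for $\eta_{b'}$ on $[b',\tau]$, extended by $1$ to $[b',a']$. We obtain $\psi^+$ by extending the function which equals $1-\phi\circ\eta_{b'}^{-1}$ on the curve and $1$ on $\{\im z\leq h\}$, for a small enough $h>0$.
\end{proof}

\subsection{Most times have many good scales}

Conditions (G2) and (G3) cannot be made more likely by increasing $M$. However, a failure of either one costs nearly $L^{-2}$, while a time interval of one scale contains $L^2$ intervals of the next.

\begin{prop}\label{many}
For each small $\ep>0$ we can choose $N,A,M$ so that the following holds for all $u\geq1$ and all large $n$, uniformly in $u$. The probability that fewer than $2\ep n$ of the scales $1,\ldots,n$ are good for $u$ is at most $L^{-(2-C\ep)n}$.
\end{prop}
\begin{proof}
We use the finer scales $\rho_j=A^{-j}$ for $0\leq j\leq j_*:=N(n+1)$. Note that $r_k=\rho_{Nk}$ and $A\leq L^\ep$.

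\emph{Step 1: conditions (G1), (G4), and (G5).} Let $X_j=\omega(u-\rho_j^2,u+\rho_j^2)/\rho_j$. Put $\xi_{j_*}=X_{j_*}$ and
\[
\xi_j=\rho_j^{-1}\left(\omega(u-\rho_j^2,u-\rho_{j+1}^2)+\omega(u+\rho_{j+1}^2,u+\rho_j^2)\right),\qquad j<j_* .
\]
These variables are independent and $\EE e^{\xi_j}\leq e^C$. By subadditivity, $\sum_jX_j\leq2\sum_j\xi_j$. Let $G$ be the event that $X_j>A$ for at most $\ep n$ indices $j$. If $A$ is large enough, then
\[
\PP(G^c)\leq\exp\left(C(j_*+1)-\ep An/2\right)\leq L^{-2n}.
\]
On $G$, condition (G1) fails for at most $2\ep n$ scales.

The events that (G4) or (G5) fails are independent for values of $k$ of the same parity. By Lemma~\ref{rare} and a union bound over sets of scales, we can choose $M$ so that the probability of more than $2\ep n$ such failures is at most $L^{-2n}$.

Let $m^-$ and $m^+$ be the numbers of scales in $\{1,\ldots,n\}$ at which (G2) and (G3) fail, respectively. By Lemma~\ref{build}, it remains to bound $\PP(G\cap\{m^-+m^+\geq(1-6\ep)n\})$.

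\emph{Step 2: condition (G2).} These conditions are independent for different $k$ and depend only on the increments of $W$ before time $u$. By Lemma~\ref{pocket},
\begin{equation}\label{past}
\PP(m^-\geq q)\leq2^n(CA^4L^{-2})^q\leq A^{Cn}L^{-2q},\qquad0\leq q\leq n.
\end{equation}

\emph{Step 3: condition (G3).} One return of the curve can spoil many scales, so we first pass to returns which use disjoint time intervals. Let $T_0=[u+\rho_1^2,\infty)$, and let $T_i=[u+\rho_{i+1}^2,u+\rho_i^2]$ for $i\geq1$. For integers $0\leq i<j\leq j_*$, call $[i,j]$ a \emph{return interval} if $\eta_u$ visits $D_{\rho_j}$ during $T_i$. Lowering $j$, while keeping $j>i$, preserves this property.

If (G3) fails at scale $k$, then $[N(k-1),Nk-2]$ is contained in a return interval. Choose one for each such $k$, and discard repetitions and intervals contained in others. Then lower right endpoints so that the remaining intervals have disjoint interiors and the same union. Next, lower each right endpoint $j$ further until $X_j\leq A$, discarding an interval if it degenerates. On $G$, this last operation removes total length at most $\ep n$. We are left with at most $n$ return intervals, of total length at least $Nm^+-3n$.

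If $[i,j]$ is a return interval and $X_j\leq A$, then by \eqref{move} the event
\[
R_{i,j}:=\left\{\eta_{u+\rho_j^2}\text{ visits }D_{A^2\rho_j}\text{ during }T_i\right\}
\]
occurs. This event depends only on the increments of $W$ over $T_i\cup\cdots\cup T_{j-1}$, so these events are independent for intervals with disjoint interiors. For large $A$,
\[
\PP(R_{i,j})\leq A^{7-(2-\ep)(j-i)} .
\]
This is trivial if $j-i\leq3$, and otherwise follows from Lemma~\ref{return} and scaling, with $R=A^{j-i-3}/\sqrt2$.

Let $R(q)$ be the event that $R_{i,j}$ occurs for every member of some family of at most $n$ intervals with disjoint interiors and total length at least $Nq-3n$. There are at most $4^{j_*+1}\leq A^n$ such families. Hence
\begin{equation}\label{future}
\PP(R(q))\leq A^{Cn}L^{-(2-\ep)q},\qquad G\cap\{m^+\geq q\}\subset R(q).
\end{equation}

The event $R(q)$ depends only on increments after time $u$, so it is independent of $m^-$. Multiplying \eqref{past} and \eqref{future} and summing over the possible values of $(m^-,m^+)$, we find that
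\[
\PP\left(G\cap\{m^-+m^+\geq(1-6\ep)n\}\right)\leq(n+1)^2A^{Cn}L^{-(2-\ep)(1-6\ep)n}\leq L^{-(2-C\ep)n}.\qedhere
\]
\end{proof}

\subsection{Coverings of the curve}

\begin{prop}\label{cover}
There is an $\ep>0$ such that, for each $T>1$, the following a.s.\ holds. For all large $n$ there are a set $Z_n\subset\eta$ and finite families $\mathcal C_{n,i}$, $1\leq i\leq\lfloor\ep n\rfloor$, of pairs $(I,\Psi)$. Here $I$ is a compact time interval and $\Psi:\CC\to[0,1]$ is a compactly supported Lipschitz function equal to $1$ on $\eta(I)$. They satisfy the following conditions, with implicit constants independent of $n$.
\begin{enumerate}
\item\label{c-exc} $Z_n$ is a finite union of arcs. The sum of the diameters of these arcs, over all $n$, is finite.
\item\label{c-cover} For each $i$, the set $\eta([1/T,T])$ is covered by $Z_n$ and the arcs $\eta(I)$ with $(I,\Psi)\in\mathcal C_{n,i}$.
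\item\label{c-level} For each $\Psi$, all but countably many of the sets $\{\Psi=s\}$, $s\in(0,1)$, meet $\eta$ in exactly two points.
\item\label{c-size} $\Lip(\Psi)\diam(\supp\Psi)\preceq1$, and $\diam(\supp\Psi)\to0$ uniformly as $n\to\infty$.
\item\label{c-overlap} Each point of $\CC$ lies in $\supp\Psi$ for at most $O(n)$ pairs, counted over all of the families $\mathcal C_{n,i}$ together.
\end{enumerate}
\end{prop}
\begin{proof}
By scaling, we may cover $\eta([1,T^2])$ instead. Recall the H\"older exponent $\alpha$, and choose $\ep$ so that $C\ep<\alpha$ in Proposition~\ref{many}.

An \emph{interval of level $k$} is an interval $[jt_{k+1},(j+1)t_{k+1}]\subset[1,\lceil T^2\rceil]$ with $j$ an integer. These intervals form a forest under inclusion. Call an interval of level $n$ \emph{exceptional} if fewer than $2\ep n$ of the scales $1,\ldots,n$ are good for its left endpoint. Let $Z_n$ be the union of the images of the exceptional intervals. Their expected number is $O(L^{\alpha n})$, and each image has diameter at most a random constant times $L^{-2\alpha n}$. This gives condition~\ref{c-exc}.

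Call an interval $I$ of level $k$ \emph{good} if $k$ is a good scale for some $u\in I$. Choose such a $u$, put $a_I=u-t_k$, and let $\psi$ be as in Definition~\ref{good}. Define $\Psi_I=\psi\circ f_{0,a_I}^{-1}$, extended by zero. Then $\Psi_I=1$ on $\eta(I)$. Condition~\ref{c-level} holds because $\Psi_I\circ\eta$ increases from $0$ to $1$ and then decreases to $0$. With $S=r_k|f_{0,a_I}'(ir_k)|$, \eqref{koebe} gives
\[
\Lip(\Psi_I)\preceq S^{-1},\qquad\diam(\supp\Psi_I)\preceq S\preceq|\eta(u)-\eta(a_I)| ,
\]
where the last bound uses $\eta_{a_I}(u)\in r_kQ_M$. We will only use levels $k\in(\ep n,n]$, so condition~\ref{c-size} follows from the uniform continuity of $\eta$.

Let $\mathcal C_{n,i}$ consist of the pairs $(I,\Psi_I)$ such that $I$ is good, has level in $(\ep n,n]$, and has exactly $i-1$ good strict ancestors with level in this range. These families are disjoint. A non-exceptional interval of level $n$ is contained in at least $\ep n$ good intervals with level in this range, so it is contained in a member of each family. This is condition~\ref{c-cover}.

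For condition~\ref{c-overlap}, it is enough to show that the supports belonging to a single level $k$ have bounded overlap. Fix $z\in\HH$, and let $z_t=f_{0,t}^{-1}(z)$ for as long as this is defined. The Loewner equation gives
\[
\partial_t(\im z_t)^2=-4(\im z_t)^2/|z_t|^2 .
\]
Suppose that $z$ lies in the supports of $\Psi_I$ and $\Psi_{I'}$, where $a_{I'}\geq a_I+t_k$. Then $z_{a_I}$ and $z_{a_{I'}}$ lie in $r_kQ_M$. For $t\in[a_I,a_I+t_k]$, we have $\im z_t\geq r_k/M$ by monotonicity, and $|z_t|\leq(2M+13A)r_k$ by \eqref{move}. So $(\im z_t)^2$ decreases by an amount $\succeq r_k^2$ during this time interval. As $(\im z_{a_I})^2\leq M^2r_k^2$, any $t_k$-separated set of times $a_I$ with $z\in\supp\Psi_I$ has bounded cardinality. Each time interval of length $t_k$ contains $a_I$ for at most $L^2+2$ intervals $I$ of level $k$, which completes the proof.
\end{proof}

\section{Proofs of the main results}\label{sec-proofs}

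The remaining arguments are deterministic. We fix a realization of $\eta$ for which Proposition~\ref{cover} holds for every integer $T\geq 2$.

\subsection{Proof of Theorem~\ref{detour}}

Fix $w$ and a direction. Almost every line in this direction avoids $0$. Since $\eta$ tends to $\infty$, a bounded segment of such a line meets $\eta$ only within $\eta([1/T,T])$ for some integer $T$. So it suffices to fix $T$ and treat segments with this property.

Put $w_1=w+1$. By condition~\ref{c-size} of Proposition~\ref{cover}, the supports at stage $n$ lie in a neighborhood $U_n$ of a fixed compact part of $\eta$, whose width tends to $0$. Since $\eta$ has zero area, $\int_{U_n}w_1\to0$. By condition~\ref{c-overlap},
\[
\sum_{i=1}^{\lfloor\ep n\rfloor}\ \sum_{(I,\Psi)\in\mathcal C_{n,i}}\int_{\supp\Psi}w_1\preceq n\int_{U_n}w_1 .
\]
So for each $n$ one of the families, which we call $\mathcal C_n$, can be chosen in such a way that
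\begin{equation}\label{small}
\sum_{(I,\Psi)\in\mathcal C_n}\int_{\supp\Psi}w_1\longrightarrow0 .
\end{equation}

Let $\mathcal H^1$ denote length measure. By the coarea formula and condition~\ref{c-level}, for each $(I,\Psi)\in\mathcal C_n$ there is an $s\in(0,1)$ such that $\{\Psi=s\}$ meets $\eta$ in two points and
\[
\int_{\{\Psi=s\}}w_1\,d\mathcal H^1\leq2\Lip(\Psi)\int_{\supp\Psi}w_1 .
\]
Let $V$ be the component of $\{\Psi>s\}$ containing $\eta(I)$, together with the bounded components of its complement. Then $V$ is a bounded simply connected domain. Its boundary is a continuum contained in $\{\Psi=s\}$, and $\diam V\leq\diam(\supp\Psi)$.

For a line $\ell$, let $\Sigma_n(\ell)$ be the sum of $\int_{\partial V}w_1\,d\mathcal H^1$ over those of these domains which meet $\ell$. Integrating over the lines in our direction, and using condition~\ref{c-size} and \eqref{small}, we get
\[
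\int\Sigma_n(\ell)\,d\ell\leq2\sum_{(I,\Psi)\in\mathcal C_n}\diam(\supp\Psi)\Lip(\Psi)\int_{\supp\Psi}w_1\longrightarrow0 .
\]
Along a subsequence, $\Sigma_n(\ell)\to0$ for almost every $\ell$. By condition~\ref{c-exc} and the Borel-Cantelli lemma, almost every $\ell$ also avoids $Z_n$ for all large $n$.

Fix a line with both properties and a segment $[x,y]$ in it as above, with $x,y\notin\eta$. Take $n$ large in the subsequence, and let $\mathcal V$ be the finite set of domains which meet $[x,y]$. They cover $[x,y]\cap\eta$, and their closures contain neither $x$ nor $y$. Consider the compact set
\[
E:=\Big([x,y]\setminus\bigcup_{V\in\mathcal V}V\Big)\cup\bigcup_{V\in\mathcal V}\partial V .
\]
It has finite length and meets $\eta$ in finitely many points.

We claim that the component $E_0$ of $E$ which contains $x$ also contains $y$. Let $z$ be the last point of $[x,y]$ which lies either in $E_0$ or in the closure of some $V\in\mathcal V$ with $\partial V\subset E_0$. By maximality, $z\in E_0$. If $z\in\overline{V'}$ for some $V'\in\mathcal V$, then the connected set $E_0$ meets $\partial V'$, because $x\notin\overline{V'}$. Hence $\partial V'\subset E_0$. So if $z\neq y$, the points of $[x,y]$ just after $z$ lie in none of the closures. They then belong to $E_0$, which is a contradiction.

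A continuum of finite length contains a rectifiable simple arc between any two of its points \cite[Chapter~3]{falconer}. Let $\sigma\subset E_0$ be such an arc from $x$ to $y$. Then
\[
\int_\sigma w\,ds\leq\int_{[x,y]}w\,ds+\Sigma_n(\ell),
\]
and $\sigma$ lies within distance $\max_{V\in\mathcal V}\diam V$ of $[x,y]$. Both errors tend to $0$ along our subsequence. \qed

\subsection{Proof of Theorem~\ref{main}}

Let $v$ be continuous on $\Omega$ and in $W^{1,p}(\Omega\setminus\eta)$. Since $\eta$ has zero area, it is enough to show that $v\in W^{1,1}(U)$ for each disk $U$ with closure in $\Omega$.

By the Meyers-Serrin construction, there are smooth functions $v_j$ on $U\setminus\eta$ which converge to $v$ both locally uniformly and in $W^{1,1}(U\setminus\eta)$. After passing to a subsequence, the function
\[
w:=|\nabla v_1|+\sum_{j\geq1}|\nabla v_{j+1}-\nabla v_j| ,
\]
extended by zero off $U\setminus\eta$, is integrable. It dominates each $|\nabla v_j|$, so
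\begin{equation}\label{upper}
|v(x)-v(y)|\leq\int_\sigma w\,ds
\end{equation}
for every rectifiable arc $\sigma$ from $x$ to $y$ in $U\setminus\eta$. Since $v$ is continuous, \eqref{upper} also holds for arcs in $U$ which meet $\eta$ in finitely many points.

Apply Theorem~\ref{detour} to $w$. For almost every horizontal or vertical line $\ell$, we obtain
\[
|v(x)-v(y)|\leq\int_{[x,y]}w\,ds\qquad\text{for all }x,y\in(\ell\cap U)\setminus\eta .
\]
For almost every such line, $w$ is integrable on $\ell$ and $\ell\cap\eta$ has zero length. The inequality then extends by continuity to all $x,y\in\ell\cap U$. Thus $v$ is absolutely continuous on almost every line parallel to an axis, with partial derivatives bounded by $w$. Hence $v\in W^{1,1}(U)$. \qed

\end{document}
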